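# Polynomial growth of the multiplicity of eigenvalues for a smooth convex membrane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a given smooth membrane in the plane the multiplicity of the $k$-th eigenvalue is $O(k^{1/2})$, and in the classical examples it grows more slowly than any power of $k$. We construct a smooth strictly convex membrane, as close to the disk as one wishes, for which it is at least $k^{1/64}$ for infinitely many $k$.

## 1. Introduction and Statement of the Result

Let $D$ be a bounded plane domain whose boundary is of class $C^\infty$. The fixed membrane problem
$$-\Delta u=\lambda u\ \text{ in }D,\qquad u|_{\partial D}=0\tag{1.1}$$
has eigenvalues $\lambda_1<\lambda_2\le\lambda_3\le\dots$, and we write $m(\lambda_k)$ for the dimension of the eigenspace $U(\lambda_k)$. We ask how fast $m(\lambda_k)$ can grow when $k\to\infty$ and $D$ stays the same.

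Bounds valid for all $D$ go back to Cheng [6], who proved $m(\lambda_2)\le3$, and to Nadirashvili [11], who proved $m(\lambda_k)\le 2k-1$. Hoffmann-Ostenhof, Michor and Nadirashvili [9] gave the bound $2k-3$ for $k\ge3$; see [3] and [4] for a gap in the multiply connected case. They stressed how few examples with large multiplicities were known, and they asked about the maximum of $m(\lambda_k)$ over all domains. Chen, Long and Zhang [5] have recently shown that this maximum is $k$ for $k\ge3$. Their extremal domains are perforated disks which depend on $k$.

Much less is known for a single smooth domain. The remainder estimate in Weyl's law [13] gives
$$m(\lambda_k)=O(k^{1/2}).$$
In dimension three or more the ball has polynomially growing multiplicities, but for the disk they never exceed $2$. For the square they are unbounded for arithmetic reasons, but they are $O(k^\varepsilon)$ for every $\varepsilon>0$; see [8] for such examples. We know of no earlier example of a smooth plane domain with unbounded multiplicities.

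**Theorem A.** *There is a strictly convex domain $D\subset\mathbb R^2$ with $C^\infty$ boundary such that*
$$m(\lambda_k)\ge k^{1/64}\qquad\text{for infinitely many }k.$$
*Such domains exist in every $C^\infty$-neighbourhood of the unit disk.*

We obtain this by iterating Theorem B of section 2.

### 1.2. Remarks

The exponent $1/64$ has not been optimized. The best possible exponent lies between $1/64$ and $1/2$, and we do not determine it.

Several ingredients of the proof are classical. Approximate eigenfunctions concentrated along a stable periodic orbit are treated in [2], and the normal form at a bouncing ball orbit in [16]. Treschev [14] observed that the Taylor coefficients of the boundary at the ends of such an orbit can be chosen so that the billiard map is formally a rotation. Lemma 3.3 is a version of this for waves. Convex domains with a large remainder in Weyl's law were constructed by Lazutkin and Terman [10].

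Arguments of this kind produce clusters of nearby eigenvalues. To make a cluster exactly degenerate we use the transversality idea of Arnol'd [1] and Colin de Verdière [7], which also underlies the examples in [5]. To separate it from the rest of the spectrum we use an averaging argument like that of Wegner [15]. The new point is that both steps can be carried out at high frequency, for polynomially many eigenfunctions and with only polynomial losses. The corrections to the boundary are then small in every $C^s$-norm.

In section 2 we state Theorem B, deduce Theorem A from it, and collect the facts we need about special functions. Section 3 contains the proof of Theorem B.

## 2. Basics and the reduction to Theorem B

### 2.1. The domains

For a smooth real $\pi$-periodic function $\sigma$ put
$$D_\sigma=\{re^{i\theta}:0\le r<e^{\sigma(\theta)}\}.$$
We call $\sigma$ *admissible* if $\|\sigma\|_{C^{10}}<\varepsilon_0$. Here $\varepsilon_0$ is so small that $\partial D_\sigma$ has positive curvature and lies in $3/4<r<3/2$. The elliptic estimates used below are uniform for admissible $\sigma$. The letters $C,c$ denote positive absolute constants.

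The domain $D_\sigma$ is symmetric under $z\mapsto-z$. *Except in the proof of Theorem A, we consider only even functions, $u(-z)=u(z)$, and we count eigenvalues and multiplicities accordingly.* If $u$ vanishes on the boundary, let
$$f_u(\theta)=e^{\sigma(\theta)}\,\partial_{\mathbf n}u(e^{\sigma(\theta)+i\theta}),$$
where $\mathbf n$ is the outer normal.

The map $z\mapsto e^{g(\theta)}z$ takes $D_\sigma$ to $D_{\sigma+g}$. It pulls back the quadratic form of $-\Delta-E$ to
$$Q_g(u)=\int_{D_\sigma}\Big(u_r^2+(r^{-1}u_\theta-g'u_r)^2-Ee^{2g}u^2\Big).$$
For smooth $u,v$ vanishing on the boundary, integration by parts gives Hadamard's formula
$$\frac d{dt}\Big|_{0}Q_{tg}(u,v)=-\int_0^{2\pi}gf_uf_v\,d\theta+\int_{D_\sigma}g\,r\big(u_r(\Delta+E)v+v_r(\Delta+E)u\big).\tag{2.1}$$
For $g=1$ the left side is $-2E\langle u,v\rangle$, and (2.1) is Rellich's identity.

**2.2. Lemma.** *Let $E\ge1$ and $0<\gamma\le1$. Let $W$ be the sum of the eigenspaces of $D_\sigma$ with $|\lambda-E|\le\gamma$. On the ball $\|g\|_{C^1}<c\gamma/E$ of complex $\pi$-periodic functions there is a holomorphic map $M$, with values in the symmetric bilinear forms on $W$ and with $\|M\|\le C$, such that:*

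1. *For real $g$ the form $M(g)$ is real, and $E$ has multiplicity $\dim\ker M(g)$ on $D_{\sigma+g}$.*
2. *$M(0)=Q_0|_W$, and $dM(0)[g]$ is given by (2.1).*
3. *If $g$ is real and smooth and $M(g)=0$, then $dM(g)[\dot g](u,v)=-\int\dot gf_{\tilde u}f_{\tilde v}\,d\theta$. Here $u\mapsto\tilde u$ is an isomorphism of norm at most $C$ from $W$ to the eigenspace $U(E)$ of $D_{\sigma+g}$.*

*Proof.* Give $H^1_0$ the norm $(\|\nabla u\|^2+E\|u\|^2)^{1/2}$. Then $\|Q_g-Q_0\|\le C\|g\|_{C^1}$, and $Q_0|_{W^\perp}$ has an inverse of norm at most $3E/\gamma$. So for $u\in W$ there is a unique $\tilde u\in u+W^\perp$ with $Q_g(\tilde u,W^\perp)=0$. It is given by a Neumann series, and $\|\tilde u\|\le C\|u\|$.

Put $M(g)(u,v)=Q_g(\tilde u,\tilde v)$. The derivative of $\tilde u$ with respect to $g$ lies in $W^\perp$, so $dM(u,v)=dQ(\tilde u,\tilde v)$. All assertions now follow from (2.1). ∎

### 2.3. Definition

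A finite set $\Lambda$ of eigenvalues of $D_\sigma$ is *stable* if the linear map
$$g\longmapsto\Big((u,v)\mapsto\int gf_uf_v\,d\theta,\quad u,v\in U(\lambda)\Big)_{\lambda\in\Lambda}$$
maps the smooth $\pi$-periodic functions onto the direct sum of the spaces of symmetric forms on the $U(\lambda)$. The empty set is stable.

**Theorem B.** *Let $\sigma_0$ be admissible and vanish on some interval, and let $\Lambda$ be a stable set for $D_{\sigma_0}$. Let $s\ge10$ and $\eta>0$. Then for every sufficiently large even $m$ there are an admissible $\sigma$ and a number $E\notin\Lambda$ with the following properties:*

1. *$\|\sigma-\sigma_0\|_{C^s}<\eta$, and $\sigma$ vanishes on some interval.*
2. *$\Lambda\cup\{E\}$ is a stable set for $D_\sigma$, and the multiplicities of the members of $\Lambda$ are unchanged.*
3. *$E\le2m^{62}$, and $E$ has multiplicity $m$.*

### 2.4. Proof of Theorem A

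Fix $s\ge10$ and $0<\eta<\varepsilon_0$. Start with the unit disk and $\Lambda=\emptyset$, and apply Theorem B repeatedly, with $s+j$ and $2^{-j}\eta$ at step $j$. We obtain functions $\sigma_j$ and eigenvalues $E_j\le 2m_j^{62}$, where $m_j\to\infty$.

The $\sigma_j$ converge in $C^\infty$ to some $\sigma$ with $\|\sigma\|_{C^s}<\eta$. For every $\varepsilon>0$ and large $j$ we have $e^{-\varepsilon}D_\sigma\subset D_{\sigma_j}\subset e^\varepsilon D_\sigma$, so the eigenvalues converge. Hence $E_j$ has multiplicity at least $m_j$ on $D_\sigma$.

Write $E_j=\lambda_k$ in the full spectrum of $D_\sigma$. Comparison with a disk gives $k\le CE_j$, and this is at most $m_j^{64}$ for large $j$. ∎

**2.5. Lemma.** *Let $\sigma_0$ and $\Lambda$ be as in Theorem B. After a rotation there are $a\in(0,\frac13)$, a finite dimensional space $Y$ of smooth $\pi$-periodic functions, and an analytic map $\beta$ from a $C^1$-neighbourhood of $0$ to $Y$ with $\beta(0)=0$, such that the following holds. The function $\sigma_0$ and all members of $Y$ vanish for $|\theta|\le3a$. If $\sigma_0+g+\beta(g)$ is admissible, then $\Lambda$ is stable for it, with unchanged multiplicities, and*
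$$\|d\beta(g)[\dot g]\|_{C^1}\le K\|\dot g\|_{L^1},$$
*where $K$ does not depend on $g$.*

*Proof.* Rotate so that $\sigma_0$ vanishes near $0$. The map in 2.3 is continuous in the $L^1$-norm. So for small $a$ it is still onto when restricted to functions vanishing for $|\theta|\le3a$. Choose a space $Y$ of such functions on which it is an isomorphism.

For each $\lambda\in\Lambda$ take the map $M_\lambda$ of 2.2 with $W=U(\lambda)$. Solve the equations $M_\lambda(g+\beta)=0$, $\beta\in Y$, by the holomorphic implicit function theorem. The remaining assertions follow from 2.2(3), since the eigenfunctions occurring there are uniformly bounded in $C^1$. ∎

### 2.6. Hermite functions

Let $P=-i\,d/dX$. Let $h_\ell$ be the real normalized Hermite functions, so that $(P^2+X^2)h_\ell=\omega^2h_\ell$ with $\omega^2=2\ell+1$. Let $\mathcal H_n$ be the span of the $h_\ell$ with $\ell\le n$; it is invariant under the unitary Fourier transform. We use the following standard facts.

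1. A polynomial of degree $d$ in $X,P$ with bounded coefficients changes the index $\ell$ by at most $d$. Its norm on $\mathcal H_n$ is $O(n^{d/2})$.
2. $|h_\ell|\le1$, and $|h_\ell(X)|\le\exp\big(-c(X^2-\omega^2)^{3/2}/|X|\big)$ for $|X|\ge\omega$.
3. For large $\ell$ and $\omega^{-1}\le\varepsilon\le\frac12$, the integral of $h_\ell^2$ over $\{X^2\ge(1-\varepsilon)\omega^2\}$ is at least $c\varepsilon$.
4. For even $\ell$ we have $|h_\ell(0)|\asymp\omega^{-1/2}$, and $h_\ell(X)=h_\ell(0)(\cos\omega X+O(1/\omega))$ for $|X|\le1$.
5. $\big|\int\chi h_\ell h_{\ell'}\big|\le C\sqrt n\,\|\chi'\|_\infty/|\ell-\ell'|$ for distinct $\ell,\ell'\le n$.
6. For $|\alpha|<\pi/2$,
$$e^{\frac i2\sin\alpha\cos\alpha\,X^2}e^{\frac i2\tan\alpha\,P^2}h_\ell=e^{i\alpha(\ell+1/2)}\sqrt{\cos\alpha}\;h_\ell(X\cos\alpha).$$

For (3), put $\mathcal E=h_\ell'^2+(\omega^2-X^2)h_\ell^2$. Then $\mathcal E(X)=\int_X^\infty2y\,h_\ell^2\,dy$ and $\mathcal E(0)\asymp\omega$. The quotient $\mathcal E/(\omega^2-X^2)$ increases on $[0,\omega)$. Hence $\mathcal E(\omega\sqrt{1-\varepsilon})\ge c\varepsilon\omega$, and by (2) the range $y>2\omega$ hardly contributes. Fact (5) follows by differentiating the Wronskian, and (6) is the propagation formula for Hermite–Gauss beams.

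### 2.7. Hankel functions

Write $H_\mu=J_\mu+iY_\mu$. For real $\mu$ with $|\mu|\le z^{2/3}$ and every $n$, as $z\to\infty$,
$$e^{i\pi(\mu/2+1/4)}\sqrt{\pi z/2}\;H_\mu(z)=\exp\Big(iz+\sum_{k=1}^ne_k(\mu^2)z^{-k}+O(z^{1-n/3})\Big).$$
The left side is even in $\mu$, and the expansion may be differentiated in $z$. The $e_k$ are polynomials of degree at most $(k+1)/2$. They are real for even $k$ and imaginary for odd $k$, and $e_1(\mu^2)=\frac i2(\mu^2-\frac14)$.

This is the Liouville–Green expansion for $y''+(1-(\mu^2-\frac14)z^{-2})y=0$; see [12]. The properties of the $e_k$ follow by induction from the Riccati equation for $y'/y$.

**2.8. Lemma.** *Put $\varrho_j=(j+2^{-1/2})^{1/2}$. For integers $0\le i,j,k,l<m$ we have*
$$|\varrho_i+\varrho_j\pm\varrho_k\pm\varrho_l|\ge c\,m^{-13/2},$$
*unless both signs are negative and $\{i,j\}=\{k,l\}$.*

*Proof.* The product of the eight expressions $\sqrt{i+x}\pm\sqrt{j+x}\pm\sqrt{k+x}\pm\sqrt{l+x}$ is a polynomial in $x$ with integer coefficients. As $x\to\infty$, three factors are $O(mx^{-1/2})$ and five are $O(x^{1/2})$. So the polynomial is $n_1x+n_0$ with $|n_1|\le Cm^3$.

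If it is not the zero polynomial, its modulus at the quadratic irrational $x=2^{-1/2}$ is at least $cm^{-3}$. Each factor is at most $Cm^{1/2}$, and the claim follows.

Otherwise one factor vanishes identically. The functions $\sqrt{j+x}$ are linearly independent, so the four indices form two equal pairs. Our expression then has the form $2\epsilon\varrho_p+2\epsilon'\varrho_{p'}$ with $\epsilon,\epsilon'\in\{0,\pm1\}$. Either its modulus is at least $cm^{-1/2}$, or its terms cancel identically, which is the excluded case. ∎

## 3. Proof of Theorem B

### 3.1. Outline and parameters

Near $\theta=0$ and $\theta=\pi$ the boundary of $D_{\sigma_0}$ consists of arcs of the unit circle. We flatten these arcs slightly, so that the diameter between them becomes a stable orbit. We choose their shape so that $m$ waves along this orbit have the same frequency $\nu$, up to an error $\nu^{-N}$ with $N$ as large as we like. Next we move the rest of the boundary to push all other eigenvalues away from $\nu^2$. Finally a tiny oscillating correction of the arcs makes the $m$ eigenvalues equal. Throughout, the map $\beta$ of 2.5 preserves $\Lambda$.

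Fix an integer $N$ which is large in terms of $s$. The letter $K$ and the symbols $O$ and $\asymp$ denote bounds which may depend on $\sigma_0,\Lambda,s,N$ but not on $m$. "Bounded" is meant in the same sense. Put
$$q=m^{14},\quad L=qm,\quad L'=m^{3/2}L,\quad\alpha=\pi/q,\quad\tau=\tan\alpha.$$
Let $\ell_0$ be an even integer with $|\ell_0-q/\sqrt2|\le1$, and let
$$\ell_j=\ell_0+jq,\qquad\Theta_\ell=\arg H_0(\nu)+\alpha(\ell+\tfrac12).$$
By 2.7 we can choose $\nu\in[m^{31},m^{31}+4]$ with $\cos\Theta_{\ell_0}=0$. Then
$$\cos\Theta_{\ell_j}=0\ \text{ for all }j\ge0,\qquad|\cos\Theta_\ell|\ge\sin\alpha\ \text{ for all other }\ell\ge0.\tag{3.1}$$
We rescale the angle $\theta$ and the angular momentum $\mu$, and introduce a small parameter:
$$X=\sqrt{\nu\tau}\,\theta,\qquad\xi=\mu/\sqrt{\nu\tau},\qquad\delta=\tau/\nu.$$
Thus $\nu\tau\asymp m^{17}$, $\delta\asymp m^{-45}$, $\delta L^2\asymp m^{-15}$ and $\delta L'^2\asymp m^{-12}$. The values $X^2=2L$ and $X^2=2L'$ correspond to $|\theta|\asymp m^{-1}$ and $|\theta|\asymp m^{-1/4}$.

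We write $\tilde h_\ell(X)=\sqrt{\cos\alpha}\,h_\ell(X\cos\alpha)$. A quantity is *negligible* if it is $O(\nu^{-3N})$.

### 3.2. Waves along a diameter

Put
$$b(r,\mu)=\sqrt r\,e^{i\pi\mu/2}H_\mu(\nu r)/|H_\mu(\nu)|.$$
For real $\phi\in\mathcal H_{L'}$ with $\|\phi\|\le2$ define
$$v_\phi(re^{i\theta})=\Big(\frac2{\pi\nu\tau r}\Big)^{1/2}\sum_{\mu\in2\mathbb Z,\ |\xi|\le m^9}\hat\phi(\xi)\,\operatorname{Re}b(r,\mu)\,e^{i\mu\theta}.$$
This is a combination of the functions $J_\mu(\nu r)e^{i\mu\theta}$. So it is a real even solution of $(\Delta+\nu^2)v=0$ in the whole plane, and its derivatives of order $d$ are $O(\nu^{2+d})$.

We evaluate $v_\phi$ on an arc $r=w(\theta)$, $|\theta|\le1$, where
$$w=1+\tfrac12\delta X^2\cos^2\alpha+\sum_{p=1}^J\delta^{p+1}w_p(X^2).$$
The $w_p$ are real polynomials of degree at most $p+1$ with bounded coefficients, to be chosen in 3.3. Since $\delta X^2=\tau^2\theta^2$, the function $w-1$ is an even polynomial in $\theta$ with coefficients $O(\tau^2)$.

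In the range considered, $\delta(1+X^2+\xi^2)^2=O(m^{-9})$. We fix $n$ in 2.7, and then $J$, so large that all truncation errors below are negligible. With this accuracy
$$\log b(w,\mu)=i\arg H_0(\nu)+i\nu(w-1)+\sum_{k\le n}\nu^{-k}\big(w^{-k}e_k(\mu^2)-e_k^*\big),$$
where $e_k^*=e_k(\mu^2)$ for even $k$ and $e_k^*=e_k(0)$ for odd $k$.

Use $\nu^{-k}\mu^{2j}=\nu^{2j-k}(\delta\xi^2)^j$ and expand $w^{-k}$. Each resulting term is $\nu^{2j-k}\delta^p$ times a polynomial in $X,\xi$ of degree at most $2p$. There are three cases.

- If $2j-k=1$, write $\nu\delta^p=\tau\delta^{p-1}$. The only such term with $p=1$ is $\frac i2\tau\xi^2$.
- If $2j=k$, then $p\ge2$. Write $\delta^p=\tau\nu^{-1}\delta^{p-1}$.
- If $2j<k$, then $p\ge1$ and $\nu^{2j-k}=O(\tau)$.

Therefore, with negligible error,
$$b(w,\mu)=e^{i\arg H_0(\nu)}\,e^{\frac i2\sin\alpha\cos\alpha\,X^2}\,e^{\Gamma}\,e^{\frac i2\tau\xi^2},\qquad\Gamma=\tau\sum_{p=1}^J\delta^p\,\Gamma_p(X,\xi).$$
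Here $\Gamma_p$ is a polynomial of degree at most $2p+2$, even in $\xi$, with bounded coefficients. Moreover $\Gamma_p-iw_p(X^2)$ depends only on $w_1,\dots,w_{p-1}$.

Expand $e^\Gamma$ up to order $\delta^J$ and replace $X^i\xi^j$ by $X^iP^j$. Call the resulting operator $G$, and put
$$B=e^{i\arg H_0(\nu)}e^{\frac i2\sin\alpha\cos\alpha\,X^2}\,G\,e^{\frac i2\tau P^2},\qquad A=\tfrac12(B+\bar B),$$
where $\bar B\phi=\overline{B\bar\phi}$. Let $B_0$ and $A_0$ be the operators obtained for $G=1$. By 2.6(6),
$$B_0h_\ell=e^{i\Theta_\ell}\tilde h_\ell,\qquad A_0h_\ell=\cos\Theta_\ell\,\tilde h_\ell.$$
For $p\ge1$ the coefficient of $\delta^p$ in $G$ has degree at most $4p$ and coefficients $O(\tau)$. So 2.6(1) gives
$$\|(A-A_0)\phi\|\le K\tau m^{-12}\|\phi\|\qquad(\phi\in\mathcal H_{L'}).\tag{3.2}$$

Insert the expansion of $b$ in the definition of $v_\phi$. By 2.6(2) we may then drop the restriction $|\xi|\le m^9$. Apply Poisson summation with $r$ held fixed. The translates by nonzero multiples of $\pi$ are negligible, again by 2.6(2). We obtain
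$$v_\phi(we^{i\theta})=w^{-1/2}(A\phi)(X)+\text{negligible},\qquad|\theta|\le1.\tag{3.3}$$

**3.3. Lemma.** *The $w_p$ can be chosen so that there is an operator $S=1+\sum_{p=1}^J\delta^pS_p$ with*
$$ASh_{\ell_j}\equiv0\pmod{\delta^{J+1}}\qquad\text{for all }j.$$
*Each $S_p$ is a polynomial in $X,P$ of degree at most $4p$ with bounded coefficients.*

*Proof.* In this proof the displayed powers of $\delta$ are powers of an indeterminate, and we compute modulo $\delta^{J+1}$. Give $X$ and $P$ the weight $1$, and $\delta$ the weight $-2$. Let $\mathcal G$ be the set of series $R=1+\sum\delta^pR_p$ such that $R_p$ has degree at most $4p$ and bounded coefficients, and such that $R^{-1}XR$ and $R^{-1}PR$ contain only terms of weight at most $1$.

Conjugation by such an $R$ does not raise weights and is the identity modulo $\delta$. Hence $\mathcal G$ is a group. It contains $\exp(\delta^pZ)$ whenever $Z$ has bounded coefficients and degree at most $2p+2$, because a commutator lowers the total degree by $2$. Conversely, if $R=1+\delta^pR_p+O(\delta^{p+1})$ lies in $\mathcal G$, then $[X,R_p]$ and $[P,R_p]$ have degree at most $2p+1$. Thus $\deg R_p\le2p+2$.

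Let $\mathcal G_\tau$ be the normal subgroup in which all $R_p$ have coefficients $O(\tau)$. We claim that $G\in\mathcal G_\tau$. The symbols of $[X,G]$ and $[P,G]$ are $i\Gamma_\xi e^\Gamma$ and $-i\Gamma_Xe^\Gamma$, and the symbol $X^i\xi^je^\Gamma$ belongs to $X^iGP^j$. Put $\tilde X=G^{-1}XG$. Then $\tilde X-X$ and $G^{-1}PG-P$ are combinations of terms $\delta^p\tilde X^iP^j$ with $p\ge1$ and $i+j\le2p+1$. The claim follows by induction on the order in $\delta$.

Put $U=\bar B^{-1}B$ and $U_0=\bar B_0^{-1}B_0$, so that $U_0h_\ell=e^{2i\Theta_\ell}h_\ell$. Conjugation by $e^{i\tau P^2/2}$ is a shear of $(X,P)$, and conjugation by $U_0$ is a rotation through the angle $2\alpha=O(\tau)$. Consequently
$$S^{-1}US\in U_0\,\mathcal G_\tau\qquad\text{for every }S\in\mathcal G.$$

Suppose that $w_1,\dots,w_{p-1}$ and $S\in\mathcal G$ have been found such that
$$V:=S^{-1}US=U_0\big(1+\tau\delta^pR+O(\delta^{p+1})\big).$$
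For $p=1$ this holds with $S=1$. By the above, $R$ has degree at most $2p+2$ and bounded coefficients. Write $R=\sum_dR^{(d)}$, where $R^{(d)}$ shifts the Hermite index by $d$. The diagonal entry $R_{\ell\ell}$ is a polynomial in $\ell$ of degree at most $p+1$.

This entry is imaginary. Indeed $\bar U=U^{-1}$, so $T\bar V=V^{-1}T$ with $T=S^{-1}\bar S=1+O(\delta)$. The diagonal entries of $TU_0^{-1}$ and $U_0^{-1}T$ agree, and the remaining terms of order $p$ give $\overline{R_{\ell\ell}}=-R_{\ell\ell}$.

The choice of $w_p$ does not affect the lower orders, and it adds $2iB_0^{-1}w_p(X^2)B_0$ to $R$. So it adds $2i\int w_p(X^2)\tilde h_\ell^2$ to $R_{\ell\ell}$. The moment $\int X^{2i}\tilde h_\ell^2$ is a real polynomial in $\ell$ of degree $i$, whose coefficients are bounded and whose leading coefficient is bounded away from zero. Hence a real $w_p$ with bounded coefficients achieves $R^{(0)}=0$.

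Now replace $S$ by $S\exp(\delta^pZ)$, where
$$Z=-\sum_{d\ne0}\frac{\tau}{1-e^{-2id\alpha}}\,R^{(d)}.$$
The quotients are bounded because $|d|\le2p+2$ and $\alpha\to0$. Since $U_0^{-1}R^{(d)}U_0=e^{-2id\alpha}R^{(d)}$, this removes the term of order $p$.

After $J$ steps we have $US=SU_0$, hence $2AS=\bar BS(1+U_0)$. By (3.1), $U_0h_{\ell_j}=-h_{\ell_j}$. ∎

### 3.4. A family of domains

All cutoffs in $\theta$ used to define domains are extended with period $\pi$. Let $g_0$ be $\log w$ multiplied by a fixed cutoff which equals $1$ for $|\theta|\le a$ and $0$ for $2a\le|\theta|\le\pi/2$. Then $\|g_0\|_{C^s}=O(\tau^2)$.

Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ for $X^2\le2L$ and to $0$ for $X^2\ge2L+q/2$. As a function of $\theta$ it can be taken to satisfy $\|\chi\|_{C^s}=O(m^{2s})$ and $\|\chi\|_{L^1}=O(1/m)$. For $0\le t\le t_0:=\nu^{-s-10}$ put
$$g_t=g_0+t\chi,\qquad D^t=e^{-t}D_{\sigma_0+g_t+\beta(g_t)}.$$
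For large $m$ these domains are admissible. For $|\theta|\le a$ the boundary of $D^t$ is $r=we^{-t(1-\chi)}$, so it equals $r=w$ where $\chi=1$.

Put $\gamma=\nu^{-s-53}$, and let $W_t$ be the sum of the eigenspaces of $D^t$ with $|\lambda-\nu^2|\le\gamma$.

**Lemma.** *For every $t$ there are $u_0,\dots,u_{m-1}\in W_t$ with the following properties.*

1. *$\|u_j\|=O(\nu^2)$ and $\|(\Delta+\nu^2)u_j\|=O(\nu^{2-N})$.*
2. *$f_{u_j}=O(\nu^{-N/2})$ in $L^2(a\le|\theta|\le\pi/2)$.*
3. *$f_{u_j}=\nu\,|h_{\ell_j}(0)|\,\big(\cos\omega_jX+O(m^{-7})\big)$ in $L^2([-1,1],dX)$, where $\omega_j=\sqrt{2q}\,\varrho_j$.*

*Proof.* Let $\phi_j=\operatorname{Re}Sh_{\ell_j}$ and $v_j=v_{\phi_j}$ for $j<m$. By 2.6(1), $\phi_j-h_{\ell_j}$ is a combination of boundedly many $h_\ell$, with $\ell\le L-q/4$ and with coefficients $O(m^{-15})$. The operator $A$ is real, and a term of order $p$ in $ASh_{\ell_j}$ is $O(m^{-15p})$. So by 3.3 and (3.3), $v_j$ is negligible on the part of $\partial D^t$ where $X^2\le2L$.

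Now fix $r\in[\frac12,2]$. By 2.7, up to a negligible error, $b(r,\mu)$ is $e^{i\tau\xi^2/2r}$ times a polynomial in $\xi$ of bounded degree with bounded coefficients. By Poisson summation and 2.6(6), $v_j$ is then a periodized combination of Hermite functions of index at most $L-q/5$, dilated by the factor $\sqrt{1+\tau^2/r^2}$ and multiplied by phases. By 2.6(2) these are $O(e^{-cq/\sqrt m})$ for $X^2\ge2L$. So $v_j$ is negligible on the whole set
$$\tfrac12\le r\le2,\qquad X^2\ge2L,\qquad|\theta|\le\pi/2.$$

Interpolate with the bounds for the derivatives of $v_j$ in 3.2. We find that $\nabla v_j=O(\nu^{-N})$ on this set, and that $v_j|_{\partial D^t}$ is $O(\nu^{-N})$ in $C^2$. Subtract from $v_j$ an even extension of its boundary values which is $O(\nu^{-N})$ in $H^2$. Let $u_j$ be the orthogonal projection of the result onto $W_t$. Then (1) holds. The spectral theorem and elliptic regularity give
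$$\|u_j-v_j\|_{H^2}\le K\nu^{4-N}/\gamma\le\nu^{-N/2},$$
and (2) follows.

By 2.7, $\partial_r(r^{-1/2}b)=i\nu r^{-1/2}b\,(1+O(m^{-27}))$ for $|\xi|\le m^9$. Since $\hat\phi_j$ is bounded, the derivation of (3.3) gives on the arc $X^2\le2L$
$$\partial_rv_j=\nu\big(\operatorname{Re}(iB\phi_j)+O(m^{-18})\big)=\pm\nu\big(\tilde h_{\ell_j}+O(m^{-15})\big).$$
On this arc $r=1+O(\tau^2)$, and the normal is radial up to $O(\tau^2)$. Also $\sqrt{2\ell_j+1}=\omega_j+O(m^{-7})$ and $|h_{\ell_j}(0)|\ge cm^{-15/4}$. So (3) follows from 2.6(4), after changing the sign of $u_j$ if necessary. ∎

We must now remove all other eigenvalues from the window. The next two lemmas show that an additional eigenfunction cannot be confined to the neighbourhood of the diameter.

**3.5. Lemma.** *Let $u\in W_t$ satisfy $\|u\|=1$ and*
$$\int(1-\chi)f_u^2\,d\theta\le\nu^{-40}.\tag{3.4}$$
*Let $F=\partial_{\mathbf n}u$, and let $F'$ be its derivative with respect to arc length. Then, in $L^2(\partial D^t)$,*
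$$\|F\|\asymp\nu,\qquad\|F'\|\le Km^{16}\|F\|.$$

*Proof.* For $d\le4$ we have $\|u\|_{H^d}=O(\nu^d)$ and $\|(\Delta+\nu^2)u\|_{H^d}=O(\gamma\nu^d)$. Rellich's identity gives $\|F\|\asymp\nu$. Moreover $\|F\|_{H^2}=O(\nu^4)$. So by (3.4) and interpolation, $F$ and $F'$ are $O(\nu^{-8})$ in $L^2$ on the two arcs where $\chi=0$.

The operators $\partial_\theta$ and $\partial_x\partial_y$ commute with $\Delta$. Green's formula therefore gives
$$\int_{\partial D^t}u_{xy}\,\partial_{\mathbf n}u_\theta=\int_{\partial D^t}u_\theta\,\partial_{\mathbf n}u_{xy}+O(1).\tag{3.5}$$
Write $\mathbf n=(\cos\vartheta,\sin\vartheta)$, $\mathbf t=(-\sin\vartheta,\cos\vartheta)$ and $\mathbf k=(-y,x)$. Both $u$ and $\Delta u$ vanish on the boundary. So the Hessian of $u$ there satisfies $u_{\mathbf{tn}}=F'$, while $u_{\mathbf{tt}}=-u_{\mathbf{nn}}$ is $F$ times the curvature. It follows that
$$u_\theta=(\mathbf k\cdot\mathbf n)F,\qquad\partial_{\mathbf n}u_\theta=(\mathbf k\cdot\mathbf t)F'+O(|F|),\qquad u_{xy}=F'\cos2\vartheta+O(|F|),$$
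$$\partial_{\mathbf n}u_{xy}=\tfrac12\sin2\vartheta\,(\partial_{\mathbf n}\Delta u-2F'')+O(|F|+|F'|).$$
Here $\partial_{\mathbf n}\Delta u=-\nu^2F+O(\gamma\nu^2)$ in $L^2$.

Insert these formulas in (3.5) and integrate the term containing $FF''$ by parts. The arcs where $\chi=0$ contribute $O(1)$. On the support of $\chi$ we have
$$\sin2\vartheta=O(1/m),\qquad\mathbf k\cdot\mathbf n=O(\tau^2/m),\qquad(\mathbf k\cdot\mathbf n)'=O(\tau^2),$$
and both $\cos2\vartheta$ and $\mathbf k\cdot\mathbf t$ tend to $1$. Hence
$$\|F'\|^2\le K(1+\tau^2\nu^2m^{-2})\|F\|^2.$$
Since $\tau\nu/m\asymp m^{16}$, this is the assertion. ∎

**3.6. Lemma.** *Let $m$ be large. If $\dim W_t>m$, then (3.4) fails for some unit vector $u\in W_t$.*

*Proof.* Let $z(\theta)$ parametrize $\partial D^t$. Fix a cutoff $\zeta$ supported in $|\theta|<a$ and equal to $1$ near $0$. For $u\in W_t$ regard
$$\psi_u=\zeta\,w^{-1/2}\,|z'(\theta)|\,\partial_{\mathbf n}u$$
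as a compactly supported function of $X$. Choose a unit vector $u$ such that $\psi_u$ is orthogonal to $\tilde h_{\ell_0},\dots,\tilde h_{\ell_{m-1}}$, and suppose that (3.4) holds. Then $\|\psi_u\|\asymp\nu(\nu\tau)^{1/4}$. Write
$$\psi=\psi_u/\|\psi_u\|=\sum_\ell a_\ell\tilde h_\ell.$$

By (3.4) we have $\|X\psi\|^2\le KL$. By 3.5 we have $\|P\psi\|^2\le Km^{32}/(\nu\tau)\le KL$. Hence $\sum\ell a_\ell^2\le KL$, and
$$\sum_{\ell>L'}a_\ell^2\le Km^{-3/2}.$$

Let $\phi\in\mathcal H_{L'}$ be a real unit vector. Green's formula gives
$$\int_{\partial D^t}v_\phi\,\partial_{\mathbf n}u=\int_{D^t}v_\phi(\Delta+\nu^2)u=O(\gamma\nu^2).$$
By (3.3), on the boundary with $|\theta|\le a$ we have $v_\phi=w^{-1/2}A\phi+O(t_0\nu^3)$. The opposite arc makes the same contribution, and the rest of the boundary is controlled by (3.4). Thus $|\langle\psi,A\phi\rangle|\le\nu^{-1}$. By (3.2), $|\langle\psi,A_0\phi\rangle|\le K\tau m^{-12}$. In view of (3.1), the sum of the $a_\ell^2$ over all $\ell\le L'$ other than the $\ell_j$ is at most $Km^{-24}$.

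Consequently $\|\psi-\psi_1\|^2\le Km^{-3/2}$, where
$$\psi_1=\sum_{j\ge m,\ \ell_j\le L'}a_{\ell_j}\tilde h_{\ell_j}.$$
This sum has at most $m^{5/2}$ terms.

Choose $\chi_1(X)$ between $0$ and $1$, equal to $0$ for $X^2\le2L+q/2$ and to $1$ for $X^2\ge2L+q$, with $|\chi_1'|\le C\sqrt L/q$. By (3.4) we have $\int\chi_1\psi^2\le\nu^{-1}$, and therefore
$$\int\chi_1\psi_1^2\le Km^{-3/2}.$$
On the other hand $2\ell_j+1\ge2L+\frac75q$ for $j\ge m$. So 2.6(3), with $\varepsilon=1/(10m)$, gives $\int\chi_1\tilde h_{\ell_j}^2\ge c/m$. By 2.6(5) each mixed integral $\int\chi_1\tilde h_{\ell_i}\tilde h_{\ell_j}$ is $O(\sqrt{LL'}/q^2)=O(m^{-12})$. Hence
$$\int\chi_1\psi_1^2\ge\big(c/m-Km^{-9}\big)\|\psi_1\|^2.$$
Since $\|\psi_1\|\to1$, this is a contradiction for large $m$. ∎

**3.7. Lemma.** *For large $m$ there is $t\in[0,t_0]$ with $\dim W_t\le m$.*

*Proof.* The family $D^t$ is analytic in $t$, so its eigenvalues and orthonormal eigenfunctions can be arranged in analytic branches $\lambda_i(t)$ and $\varphi_i(t)$. By (2.1),
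$$\lambda_i'(t)=\int\kappa\,f_{\varphi_i}^2\,d\theta,\qquad\kappa=1-\chi-d\beta(g_t)[\chi].$$
By 2.5 the last term of $\kappa$ is $O(1/m)$ and vanishes on the support of $\chi$. So $\kappa\ge\frac12(1-\chi)\ge0$.

Let $\Psi$ be a smooth nondecreasing function with $-4\gamma\le\Psi\le0$, such that $\Psi'\ge1$ on $[\nu^2-\gamma,\nu^2+\gamma]$ and $\Psi=0$ beyond $\nu^2+2\gamma$. There are $O(\nu^2)$ eigenvalues below $\nu^2+2\gamma$. Hence
$$\sum_i\Psi(\lambda_i(t))=O(\nu^2\gamma)=O(\nu^{-s-51}).$$
If $\dim W_t>m$ for all $t$, then by 3.6 the derivative of this sum is at least $\frac12\nu^{-40}$. The sum would increase by at least $\frac12\nu^{-s-50}$ on $[0,t_0]$, which is impossible. ∎

### 3.8. Proof of Theorem B

Fix $t$ as in 3.7 and take $u_0,\dots,u_{m-1}$ from 3.4. Let $\zeta_0$ be a smooth function supported in $[-1,1]$ with integral $4$. For a vector $y=(y_{ij})_{0\le i\le j<m}$ put
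$$g^y=\zeta_0(X)\sum_{i\le j}y_{ij}\cos(\omega_i+\omega_j)X,$$
extended with period $\pi$ in $\theta$.

By 2.8, each frequency $\omega_i+\omega_j\pm\omega_k\pm\omega_l$ has modulus at least $cm^{1/2}$, except in the case excluded there. The Fourier transform of $\zeta_0$ decays rapidly. So 3.4(3) gives, for $i\le j$ and $k\le l$,
$$\int\zeta_0(X)\cos\big((\omega_i+\omega_j)X\big)f_{u_k}f_{u_l}\,dX=\nu^2|h_{\ell_k}(0)h_{\ell_l}(0)|\,\big(I_{ij,kl}+O(m^{-7})\big),\tag{3.6}$$
where $I$ is the identity matrix. There are at most $m^2$ pairs, so the matrix (3.6) has a bounded inverse. In particular the $u_j$ are linearly independent, and therefore they form a basis of $W_t$.

Let $M$ be the map of 2.2 for the domain $D^t$, the value $\nu^2$ and the space $W_t$. Define
$$\Phi(y)=\Big(M\big(g^y+\beta(g_t+g^y)-\beta(g_t)\big)(u_k,u_l)\Big)_{k\le l}.$$
For large $m$ this map has the following properties, with an absolute constant $C$.

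- It is holomorphic and bounded by $\nu^C$ on the ball $|y|<\gamma\nu^{-C}$, and it is real for real $y$.
- $|\Phi(0)|\le\nu^{C-N}$, by 3.4(1).
- $\|d\Phi(0)^{-1}\|\le\nu^C$.

To check the last property we use (2.1). The boundary term coming from $g^y$ is the matrix (3.6) multiplied by $-2(\nu\tau)^{-1/2}$. The boundary term coming from $d\beta$ is $O(\nu^{C-N})$ by 3.4(2), since the members of $Y$ vanish for $|\theta|\le a$. The interior term is $O(\nu^{C-N})$ by 3.4(1).

By Cauchy's estimates the second derivative of $\Phi$ is $O(\nu^{3C}\gamma^{-2})$ on the ball of half the radius. Recall that $\gamma=\nu^{-s-53}$ does not depend on $N$. If $N$ is large enough in terms of $s$, the map
$$y\longmapsto y-d\Phi(0)^{-1}\Phi(y)$$
is therefore a contraction of the real ball $|y|\le2\nu^{2C-N}$. At its fixed point $y$ we have $\Phi(y)=0$, and $d\Phi(y)$ is invertible. Put
$$\sigma=\sigma_0+g_t+g^y+\beta(g_t+g^y),\qquad E=e^{-2t}\nu^2.$$

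By 2.2(1), $\nu^2$ has multiplicity $m$ on $e^{-t}D_\sigma$. So $E$ has multiplicity $m$ on $D_\sigma$, and for large $m$ we have $\max\Lambda<E\le2m^{62}$. By 2.5 the members of $\Lambda$ keep their multiplicities.

The set $\Lambda\cup\{E\}$ is stable. Indeed, variations in $Y$ produce arbitrary forms on the eigenspaces belonging to $\Lambda$. The variations $g^{\dot y}+d\beta[g^{\dot y}]$ produce zero on those eigenspaces. By 2.2(3) and the invertibility of $d\Phi(y)$, they produce arbitrary forms on $U(E)$.

Finally, $\sigma$ vanishes for $2a\le\theta\le3a$, and
$$\|\sigma-\sigma_0\|_{C^s}\le K\big(\tau^2+t_0m^{2s}+\nu^{s+1}|y|\big)\longrightarrow0\qquad(m\to\infty).$$
So for large $m$ the function $\sigma$ is admissible and $\|\sigma-\sigma_0\|_{C^s}<\eta$. ∎
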